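\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Real}{\mathbb R}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\grad}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title{Spectral Clusters and the Uniqueness of Finite Energy Solutions\\ to the Zakharov System in Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that finite energy solutions of the Zakharov system with Dirichlet boundary conditions are unique in every bounded Lipschitz domain of the plane. No smallness and no auxiliary space-time bound is assumed. As a consequence, the system is locally well-posed in the energy space $H^1_0\times L^2\times H^{-1}$, and globally well-posed when the mass is below that of the ground state. To our knowledge, uniqueness at this regularity was open even for the disc, where the existing theory requires one more derivative. We compare two solutions in $L^2\times H^{-1/2}\times H^{-3/2}$. The half derivative lost in this comparison is recovered, up to a logarithm, from a pointwise bound on spectral clusters, and Yudovich's argument absorbs the logarithm. The cluster bound is classical for smooth boundaries, and we prove it for Lipschitz ones. The uniqueness theorem also holds on every smooth compact surface.
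\end{abstract}

\section{Introduction}
The Zakharov system \cite{Zakharov72} models Langmuir waves in a plasma. It couples the complex envelope $u$ of the electric field to the real fluctuation $n$ of the ion density:
\begin{equation}\label{def:Z}
\left\{
\begin{array}{l}
 i\partial_t u+\Delta u = nu,\\
 \partial_t^2 n-\Delta n=\Delta\abs{u}^2 .
\end{array}
\right.
\end{equation}
We study \eqref{def:Z} in a bounded open set $\Omega\subset\Real^2$, with $u=n=0$ on $\partial\Omega$. Smooth solutions conserve the mass $\norm{u}_2^2$ and the energy
\begin{equation}\label{def:energy}
\mathcal E=\norm{\grad u}_2^2+\frac12\norm{n}_2^2+\frac12\norm{(-\Delta)^{-1/2}\partial_t n}_2^2+\int_\Omega n\abs{u}^2\,dx ,
\end{equation}
so the natural phase space for $(u,n,\partial_t n)$ is $H^1_0\times L^2\times H^{-1}$. Compactness produces solutions in this space, but says nothing about whether they are determined by their data. Our aim is to show that they are, whenever $\Omega$ is Lipschitz.

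In the whole plane the theory is well developed. Weak solutions were constructed by Sulem and Sulem \cite{SulemSulem79}, and global smooth solutions of small mass by Added and Added \cite{AddedAdded84}. Well-posedness in the energy space is due to Bourgain and Colliander \cite{BourgainColliander96}; see also Ginibre, Tsutsumi and Velo \cite{GTV97}. Bejenaru, Herr, Holmer and Tataru \cite{BHHT09} lowered the regularity to $L^2\times H^{-1/2}\times H^{-3/2}$, and Masmoudi and Nakanishi \cite{MasmoudiNakanishi09} showed that uniqueness in the energy space is unconditional. On the flat torus, well-posedness and unconditional uniqueness in the energy space were proved by Kishimoto \cite{Kishimoto13,Kishimoto22}. These low regularity results depend on the Fourier transform, either through dispersive estimates or through an explicit description of the resonant frequencies.

Neither tool is available in a general domain. There the closest results we know are those of Chueshov and Shcherbina \cite{ChueshovShcherbina05}, for a damped version of the system, and of Ozawa and Tomioka \cite{OzawaTomioka22}. They give existence and uniqueness at the level of $H^2\times H^1\times L^2$, a full derivative above the energy. The gap does not occur for the cubic Schr\"odinger equation, whose $H^1_0$ solutions are unique in planar domains by the work of Vladimirov \cite{Vladimirov84} and of Ogawa and Ozawa \cite{OgawaOzawa91}. Their proofs adapt the argument of Yudovich \cite{Yudovich63} for the Euler equations, which tolerates the loss of a logarithm in an energy estimate. The direct energy estimate for \eqref{def:Z} loses a power.

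Theorem \ref{thm:unique} in \S\ref{sec:unique} closes the gap. It states that any two finite energy solutions in a bounded Lipschitz domain satisfy a H\"older stability estimate in $L^2\times H^{-1/2}\times H^{-3/2}$, the space of \cite{BHHT09}. In \S\ref{sec:wp} we deduce well-posedness and conservation of energy, and in \S\ref{sec:surfaces} we treat compact surfaces. We do not settle the case of an arbitrary open set; see Remark \ref{rmk:open}.

Let us describe the proof. If $(w,m)$ is the difference of two solutions, the growth of its norm is governed by integrals such as $\int m\,u\,\bar w$, with $m\in H^{-1/2}$, $u\in H^1$ and $w\in L^2$. When all three factors have frequency $\lambda$, the estimate at a fixed time loses $\lambda^{1/2}$. However, during a time $1/\lambda$ the ion wave makes only a bounded number of oscillations, while the Schr\"odinger wave travels a distance of order one and cannot stay concentrated near any point. Averaging over such intervals recovers exactly the factor $\lambda^{1/2}$. When $u$ and $w$ have very different frequencies, their product oscillates rapidly and we integrate by parts in time, as in the method of normal forms \cite{Shatah85}. The resulting sum over frequencies diverges only logarithmically, and so Yudovich's argument applies. Combining that argument with time intervals of length $1/\lambda$ is an idea of Burq, G\'erard and Tzvetkov \cite{BGT04}; for its use with a negative Sobolev norm, see for instance \cite{AzzamBedrossian}.

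The geometry of $\Omega$ enters through one inequality only, the sharp $L^\infty$ bound for spectral clusters of unit width (Lemma \ref{lem:cluster}). We need no Strichartz estimate and no description of reflected rays, and this is why a Lipschitz boundary is enough.

\subsubsection*{Notation and Conventions}
Let $A=1-\Delta$ with Dirichlet boundary conditions and let $\Lambda=A^{1/2}$. Fix an orthonormal basis of real eigenfunctions, $\Lambda e_j=\omega_je_j$ with $\omega_j\geq1$, and write $\hat f(j)=\int fe_j\,dx$. For $s\in\Real$, the space $H^s$ is defined by the norm
\[
\norm{f}_{H^s}^2=\sum_j\omega_j^{2s}|\hat f(j)|^2 .
\]
Thus $H^1$ means $H^1_0(\Omega)$ from now on. The energy space is $X=H^1\times L^2\times H^{-1}$, where the last two components are real.

\begin{definition}[Finite energy solution]
A pair $(u,n)$ is a finite energy solution of \eqref{def:Z} on a time interval if $(u,n,\partial_tn)\in L^\infty_tX$ and, for every $j$, in the sense of distributions in time,
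\[
i\partial_t\hat u(j)-(\omega_j^2-1)\hat u(j)=\int nu\,e_j\,dx,\qquad
\partial_t^2\hat n(j)+(\omega_j^2-1)\int\big(n+\abs{u}^2\big)e_j\,dx=0 .
\]
\end{definition}

The coefficients of $u$, $n$ and $\partial_tn$ are then Lipschitz in time. Hence the solution is weakly continuous in $X$, and its value at each time is well defined.

Except in Lemma \ref{lem:cluster}, the letters $\kappa,\lambda,\mu$ denote dyadic numbers $1,2,4,\dots$. We write $f_\lambda=P_\lambda f$ for the orthogonal projection onto the eigenfunctions with $\lambda\le\omega_j<2\lambda$. It commutes with complex conjugation. We write $\norm{\cdot}_p$ for the norm of $L^p(\Omega)$. In mixed norms the inner norm is on the right, so that
\[
\norm{f}_{L^\infty_xL^2_t(I)}=\sup_{x\in\Omega}\Big(\int_I\abs{f(t,x)}^2dt\Big)^{1/2},\qquad
\norm{f}_{L^2_xL^\infty_t(I)}=\Big(\int_\Omega\sup_{t\in I}\abs{f(t,x)}^2dx\Big)^{1/2}.
\]
Constants implied by $\lesssim$ may depend on $\Omega$ and, from \S\ref{sec:unique} on, on a bound $M$ in the energy space. They never depend on frequencies or time intervals.

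\section{Lemmas}\label{sec:lemmas}
Three facts about the Dirichlet Laplacian will be used. The first is the pointwise bound on spectral clusters. On closed manifolds it follows from H\"ormander's theorem on the spectral function \cite{Hormander68}. For smooth boundaries, see Grieser \cite{Grieser02}, Sogge \cite{Sogge02}, and Smith and Sogge \cite{SmithSogge07}. We do not know a reference for Lipschitz domains, so we give a proof. It uses the multipliers of Rellich \cite{Rellich40} and Morawetz, the latter in the way they are applied to the Helmholtz equation in \cite{PerthameVega99}.

\begin{lemma}\label{lem:cluster}
Let $\Omega\subset\Real^2$ be a bounded Lipschitz domain. Then
\begin{equation}\label{ineq:cluster}
\sup_{x\in\Omega}\ \sum_{\lambda\le\omega_j<\lambda+1}e_j(x)^2\lesssim\lambda\qquad\text{for all real }\lambda\geq1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $f\in H^1_0(\Omega)$ be real with $\Delta f\in L^2$, and set
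\[
g=-\Delta f-\lambda^2f,\qquad S=\lambda^2\norm{f}_2^2+\norm{g}_2^2 .
\]
We will show that
\begin{equation}\label{ineq:helmholtz}
\norm{f}_\infty^2\lesssim S/\lambda .
\end{equation}
If $f$ is a combination of the eigenfunctions in \eqref{ineq:cluster}, then $S\lesssim\lambda^2\norm{f}_2^2$, and \eqref{ineq:helmholtz} gives $\norm f_\infty^2\lesssim\lambda\norm f_2^2$. The choice $f=\sum e_j(x)e_j$ then yields \eqref{ineq:cluster}.

We first reduce to a smooth boundary. By \cite[Theorem 1.12]{Verchota84}, there are smooth domains $\Omega_k\subset\Omega$, a smooth vector field $Y_0$ on $\Real^2$ and a constant $c_0>0$ with the following properties. Each compact subset of $\Omega$ lies in $\Omega_k$ for large $k$, and $Y_0\cdot N\geq c_0$ on every $\partial\Omega_k$, where $N$ is the outward unit normal. Let $f_k$ be the orthogonal projection of $f$ onto $H^1_0(\Omega_k)$ for the inner product $\int(\grad f\cdot\grad\phi+\lambda^2f\phi)$. Then $f_k\to f$ in $H^1_0(\Omega)$ and
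\[
-\Delta f_k-\lambda^2f_k=g+2\lambda^2(f-f_k)\quad\text{in }\Omega_k .
\]
It is therefore enough to prove \eqref{ineq:helmholtz} in a smooth domain, with a constant depending only on $Y_0$ and $c_0$. In that case the second derivatives of $f$ are square integrable.

For any smooth vector field $Y$, integration by parts gives
\begin{equation}\label{eq:rellich}
\int_\Omega g\,\big(2Y\cdot\grad f+f\dv Y\big)
=2\int_\Omega\sum_{i,j}\partial_iY_j\,\partial_if\,\partial_jf-\frac12\int_\Omega f^2\,\Delta\dv Y-\int_{\partial\Omega}(Y\cdot N)(\partial_Nf)^2 .
\end{equation}
The term containing $\lambda^2$ drops out, since it is a multiple of $\int\dv(f^2Y)$. We also have $\norm{\grad f}_2^2=\lambda^2\norm f_2^2+\int fg\lesssim S$. Taking $Y=Y_0$ in \eqref{eq:rellich}, we obtain
\begin{equation}\label{ineq:trace}
\int_{\partial\Omega}(\partial_Nf)^2\lesssim S .
\end{equation}

Now fix $x\in\Omega$. For $R\geq1$ to be chosen, put
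\[
\epsilon=R/\lambda,\qquad r(y)=\big(\abs{y-x}^2+\epsilon^2\big)^{1/2},\qquad \psi=\epsilon^2r^{-3}.
\]
With absolute constants,
\[
\abs{\grad r}\le1,\quad \grad^2r\geq\psi\,\mathrm{Id},\quad 0\le\Delta r\le2\lambda,\quad \psi\le\lambda,\quad |\Delta^2r|+\abs{\Delta\psi}\lesssim r^{-3}.
\]
Take $Y=\grad r$ in \eqref{eq:rellich}. The boundary term need not have a sign, but it is controlled by \eqref{ineq:trace}. Hence
\[
\int\psi\abs{\grad f}^2\lesssim S+\int f^2r^{-3}.
\]
On the other hand, multiplying the definition of $g$ by $\psi f$ gives
\[
R^2\int f^2r^{-3}=\lambda^2\int\psi f^2=\int\psi\abs{\grad f}^2-\frac12\int f^2\Delta\psi-\int\psi fg\lesssim S+\int f^2r^{-3}.
\]
The constant does not depend on $R$. Fixing $R$ large, we conclude that $\int f^2r^{-3}\lesssim S$.

Finally, $(\lambda^2-\Delta)f=g+2\lambda^2f$. Let $\Gamma$ be the fundamental solution of $1-\Delta$ in $\Real^2$, which has a logarithmic singularity and decays exponentially. By the maximum principle, the Dirichlet Green function of $\lambda^2-\Delta$ lies between $0$ and $\Gamma(\lambda(x-y))$. Thus
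\begin{align*}
\abs{f(x)}&\le\int\Gamma(\lambda(x-y))\big(\abs{g(y)}+2\lambda^2\abs{f(y)}\big)dy\\
&\lesssim\lambda^{-1}\norm g_2+\lambda^2\Big(\int\Gamma(\lambda(x-y))^2r^3dy\Big)^{1/2}\Big(\int f^2r^{-3}\Big)^{1/2}.
\end{align*}
The first integral in the last line is $O(\lambda^{-5})$, and \eqref{ineq:helmholtz} follows.
\end{proof}

The next lemma restates \eqref{ineq:cluster} as a smoothing effect. For a free Schr\"odinger wave of frequency $\lambda$ and unit mass, $\abs{f(t,x)}$ may reach the size $\lambda$, but its quadratic mean over a time $1/\lambda$ is only $O(\lambda^{1/2})$.

\begin{lemma}\label{lem:smoothing}
Assume \eqref{ineq:cluster}. Let $I$ be a compact interval with $0<\abs I\le1/\lambda$, and let $f=P_\lambda f$ be Lipschitz from $I$ to $L^2$. Then
\[
\norm f_{L^\infty_xL^2_t(I)}\lesssim\abs I^{-1/2}\norm f_{L^2(I\times\Omega)}+\int_I\norm{(i\partial_t-A)f}_2\,dt .
\]
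\end{lemma}

\begin{proof}
We may assume $I\subset[0,1/\lambda]$. Choose a Schwartz function $\chi$ with $\abs\chi\geq1$ on $[0,1]$ whose Fourier transform is supported in $[-1,1]$. Given $\phi=P_\lambda\phi$ and $x\in\Omega$, write
\[
\chi(\lambda t)\,e^{-itA}\phi(x)=\sum_{k=\lambda}^{2\lambda-1}\phi_k(t),\qquad
\phi_k(t)=\chi(\lambda t)\sum_{k\le\omega_j<k+1}e^{-it\omega_j^2}\hat\phi(j)e_j(x).
\]
The time frequencies of $\phi_k$ lie, up to sign, in $[k^2-\lambda,(k+1)^2+\lambda]$. Since $k\geq\lambda$, these intervals have bounded overlap. By Plancherel's theorem, the Cauchy--Schwarz inequality and \eqref{ineq:cluster},
\[
\int_I|e^{-itA}\phi(x)|^2dt\lesssim\sum_k\norm{\phi_k}_{L^2(\Real)}^2\lesssim\sum_k\frac k\lambda\sum_{k\le\omega_j<k+1}|\hat\phi(j)|^2\lesssim\norm\phi_2^2 .
\]
For general $f$, apply Duhamel's formula from a time at which $\norm{f(t)}_2$ is smallest, and use this bound together with Minkowski's inequality.
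\end{proof}

Eigenfunctions of a Lipschitz domain have limited smoothness at the boundary, so we cannot expect a product to be sharply localized in frequency. The following elementary substitute uses only one derivative. Estimate \eqref{ineq:log} is a form of the Brezis--Gallouet inequality \cite{BrezisGallouet80}. The proof is in the appendix.

\begin{lemma}\label{lem:products}
Assume \eqref{ineq:cluster}. For $f,g\in L^2$ and $u\in H^1$,
\begin{gather}
\norm{f_\lambda}_\infty\lesssim\lambda\norm{f_\lambda}_2,\qquad \norm{P_\lambda(fg)}_2\lesssim\lambda\norm f_2\norm g_2,\label{ineq:bernstein}\\
\norm{P_\kappa(f_\lambda g_\mu)}_2\lesssim\frac{\lambda\mu}{\max(\kappa,\lambda,\mu)}\norm{f_\lambda}_2\norm{g_\mu}_2,\label{ineq:product}\\
\norm{P_\lambda(fu)}_2\lesssim\sqrt{\log2\lambda}\;\norm f_2\norm u_{H^1},\label{ineq:log}\\
\norm{P_\lambda(fu)}_2\lesssim\lambda\norm f_{H^{-1/2}}\norm u_{H^1}.\label{ineq:negative}
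\end{gather}
\end{lemma}

\section{Uniqueness of finite energy solutions to \eqref{def:Z}}\label{sec:unique}
From here on, \eqref{ineq:cluster} is the only property of the boundary that we use.

\begin{theorem}[Uniqueness and stability]\label{thm:unique}
Let $\Omega\subset\Real^2$ be a bounded Lipschitz domain or, more generally, a bounded open set satisfying \eqref{ineq:cluster}. Let $(u_1,n_1)$ and $(u_2,n_2)$ be finite energy solutions of \eqref{def:Z} on a common time interval, with $\norm{(u_i,n_i,\partial_tn_i)}_{L^\infty_tX}\le M$. Define
\[
D(t)^2=\norm{u_1-u_2}_2^2+\norm{n_1-n_2}_{H^{-1/2}}^2+\norm{\partial_tn_1-\partial_tn_2}_{H^{-3/2}}^2 .
\]
There is a constant $C=C(\Omega,M)$ such that, for all $s,t$ in the interval,
\begin{equation}\label{ineq:stability}
D(t)\le C\,D(s)^{\exp(-C\abs{t-s})}.
\end{equation}
In particular, two finite energy solutions with the same data coincide.
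\end{theorem}

\begin{remark}
The solutions may be large. They are not assumed to conserve energy, to be strongly continuous in $X$, or to be limits of smooth solutions.
\end{remark}

\begin{remark}\label{rmk:open}
Condition \eqref{ineq:cluster} does not hold for every bounded open set. It fails, for example, if $\Omega$ has components which are discs of arbitrarily small radius. We do not know whether uniqueness can fail in the absence of \eqref{ineq:cluster}.
\end{remark}

\begin{proof}
Define
\[
w=u_1-u_2,\qquad m=n_1-n_2,\qquad q=\Lambda^{-1}\partial_tm,\qquad \rho=\abs{u_1}^2-\abs{u_2}^2=\re\big((u_1+u_2)\bar w\big).
\]
Then $D^2=\norm w_2^2+\norm m_{H^{-1/2}}^2+\norm q_{H^{-1/2}}^2$, and
\begin{equation}\label{eq:difference}
(i\partial_t-A)w=F:=(n_1-1)w+mu_2,\qquad \partial_tm=\Lambda q,\qquad \partial_tq=-(\Lambda-\Lambda^{-1})(m+\rho).
\end{equation}
We have $w\in L^\infty_tH^1$ and $m,q\in L^\infty_tL^2$. Since $H^1\subset L^4$, all three time derivatives are in $L^\infty_tH^{-1}$. Therefore $D^2$ is Lipschitz and, for almost every time,
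\begin{equation}\label{eq:energy}
\frac12\frac d{dt}D^2=\im\int mu_2\bar w\,dx-\int q\rho\,dx+\int q\,A^{-1}(m+\rho)\,dx .
\end{equation}
By \eqref{ineq:log} we have $\norm{\rho_\kappa}_2\lesssim\sqrt{\log2\kappa}\,D$. The last term of \eqref{eq:energy} is thus at most $\norm q_{H^{-1/2}}\norm{m+\rho}_{H^{-3/2}}\lesssim D^2$.

The other two terms are built from integrals $\int gu\bar w\,dx$, where $g$ is $m$ or $q$, and $(u,n)$ is one of the two solutions. Fix such a choice. Let $J$ be a compact time interval of length $0<h\le1$, let $K\geq2$ be dyadic, and set
\[
\delta=\sup_JD,\qquad L=\log_2K .
\]
The main part of the proof is the estimate
\begin{equation}\label{ineq:main}
\abs{\int_J\int gu\bar w\,dx\,dt}\lesssim\big(h^{1/3}+hL\big)\delta^2+hK^{-1/2}.
\end{equation}

We first record what the equations say about each frequency. Put $G=(i\partial_t-A)u=(n-1)u$. By \eqref{eq:difference} and Lemma \ref{lem:products}, on $J$ we have
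\begin{equation}\label{ineq:pieces}
\norm{g_\kappa}_2\lesssim\kappa^{1/2}\delta,\qquad
\norm{\partial_tg_\kappa}_2\lesssim\kappa^{3/2}\delta,\qquad
\norm{G_\lambda}_2\lesssim\sqrt{\log2\lambda},\qquad
\norm{F_\mu}_2\lesssim\mu\delta .
\end{equation}
For the last bound we used \eqref{ineq:bernstein} on $(n_1-1)w$ and \eqref{ineq:negative} on $mu_2$. Next set
\[
a_\lambda(t)=\lambda\norm{u_\lambda(t)}_2,\qquad b_\mu(t)=\norm{w_\mu(t)}_2 ,
\]
so that $\sum a_\lambda^2\lesssim1$ and $\sum b_\mu^2\le\delta^2$. There are at most $2L$ dyadic numbers up to $K$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{ineq:sums}
\sum_{\lambda\le K}\norm{a_\lambda}_{L^2(J)}\lesssim\sqrt{hL},\qquad
\sum_{\mu\le K}\norm{b_\mu}_{L^2(J)}\lesssim\sqrt{hL}\,\delta,\qquad
\sum_{\lambda,\mu\le K}\int_Ja_\lambda b_\mu\,dt\lesssim hL\delta .
\end{equation}
The integral in \eqref{ineq:main} is the sum of the terms
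\[
T_{\kappa\lambda\mu}=\int_J\int g_\kappa u_\lambda\bar w_\mu\,dx\,dt .
\]
Write $\nu=\max(\lambda,\mu)$ and $\sigma=\max(\kappa,\nu)$. By \eqref{ineq:product},
\begin{equation}\label{ineq:trivial}
\abs{T_{\kappa\lambda\mu}}\lesssim\frac\mu\sigma\int_J\norm{g_\kappa}_2\,a_\lambda b_\mu\,dt .
\end{equation}
We will often use that $\sum_\kappa\kappa^{1/2}/\sigma\lesssim\nu^{-1/2}$, and that $O(\log2\nu)$ pairs $(\lambda,\mu)$ share a given value of $\nu$. We divide the triples into five cases. In each case, the triples already treated are excluded.

\medskip\noindent\emph{Case 1: $\sigma>K$.}
The energy bounds give $\norm{g_\kappa}_2+a_\lambda+\mu b_\mu\lesssim1$, so $\abs{T_{\kappa\lambda\mu}}\lesssim h/\sigma$ by \eqref{ineq:trivial}. These terms contribute at most a constant times
\[
h\sum_{\sigma>K}\frac{(\log2\sigma)^2}{\sigma}\lesssim hK^{-1/2}.
\]
In the remaining cases all frequencies are at most $K$.

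\medskip\noindent\emph{Case 2: $\nu\le1/h$.}
By \eqref{ineq:trivial} and \eqref{ineq:pieces}, the contribution is at most a constant times
\[
h\delta^2\sum_{\nu\le1/h}\nu^{1/2}\log2\nu\lesssim h^{1/3}\delta^2 .
\]

\medskip\noindent\emph{Case 3: $\kappa\geq\nu^2$.}
Here $\abs{T_{\kappa\lambda\mu}}\lesssim\mu\kappa^{-1/2}\delta\int_Ja_\lambda b_\mu\,dt$, and $\sum_{\kappa\geq\nu^2}\mu\kappa^{-1/2}\lesssim1$. By \eqref{ineq:sums}, the contribution is $O(hL\delta^2)$.

\medskip\noindent\emph{Case 4: $\nu\geq4\min(\lambda,\mu)$.}
Recall that now $\nu>1/h$ and $\kappa<\nu^2$. For $f=P_\lambda f$ and $v=P_\mu v$, define the finite sum
\[
B(f,v)=\sum_{j,k}\frac{\hat f(j)\,\overline{\hat v(k)}}{\omega_j^2-\omega_k^2}\;e_je_k ,
\]
taken over $\lambda\le\omega_j<2\lambda$ and $\mu\le\omega_k<2\mu$. If $\lambda>\mu$, expanding the denominator gives $B(f,v)=\sum_{l\geq0}(A^{-l-1}f)(A^l\bar v)$. If $\lambda<\mu$, it gives $B(f,v)=-\sum_{l\geq0}(A^lf)(A^{-l-1}\bar v)$. The operator $A$ is at least $\nu^2$ on the higher frequency factor and at most $\nu^2/4$ on the lower one. Applying \eqref{ineq:product} to each term and summing a geometric series, we find
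\begin{equation}\label{ineq:B}
\norm{P_\kappa B(f,v)}_2\lesssim\frac{\lambda\mu}{\nu^2\sigma}\norm f_2\norm v_2 .
\end{equation}
The equations for $u$ and $w$ give
\[
u_\lambda\bar w_\mu=i\partial_tB(u_\lambda,w_\mu)-B(G_\lambda,w_\mu)+B(u_\lambda,F_\mu).
\]
Multiply by $g_\kappa$, integrate over $J\times\Omega$, and integrate by parts in time in the first term. By \eqref{ineq:B} and \eqref{ineq:pieces},
\[
\abs{T_{\kappa\lambda\mu}}\lesssim\frac{\kappa^{1/2}}{\nu\sigma}\,\delta^2+\frac{\kappa^{1/2}}{\nu}\,\delta\int_Ja_\lambda b_\mu\,dt+\frac{\kappa^{1/2}}{\sigma}\sqrt{\log2\nu}\;h\delta^2 .
\]
The three terms come from the endpoints of $J$, from $\partial_tg_\kappa$, and from $G$ and $F$, respectively. The sum of the first is bounded by $\delta^2\sum_{\nu>1/h}\nu^{-3/2}\log2\nu\lesssim h\delta^2$. For the second, $\sum_{\kappa<\nu^2}\kappa^{1/2}/\nu\lesssim1$, and \eqref{ineq:sums} gives $O(hL\delta^2)$. The sum of the third is bounded by $h\delta^2\sum_\nu\nu^{-1/2}(\log2\nu)^{3/2}\lesssim h\delta^2$.

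\medskip\noindent\emph{Case 5: $\mu\in\{\lambda/2,\lambda,2\lambda\}$.}
This case contains the resonant interactions. Since $\sigma\geq\nu>1/h$, we can divide $J$ into intervals $I$ with $1/(2\sigma)\le\abs I\le1/\sigma$. Let $\phi=A^{-1}g_\kappa$. We use the inequality
\[
\sup_{t\in I}\abs{f(t,x)}\le\abs{f(t_0,x)}+\int_I\abs{\partial_tf(t,x)}dt,\qquad t_0\in I,
\]
for $f=g_\kappa$, $\phi$ and $\grad\phi$. Together with \eqref{ineq:pieces} and $\kappa\abs I\le1$, it gives
\begin{equation}\label{ineq:frozen}
\norm{g_\kappa}_{L^2_xL^\infty_t(I)}\lesssim\kappa^{1/2}\delta,\qquad
\norm{\phi}_{L^2_xL^\infty_t(I)}+\norm{\grad\phi}_{L^2_xL^\infty_t(I)}\lesssim\kappa^{-1/2}\delta .
\end{equation}
Lemma \ref{lem:smoothing} and \eqref{ineq:pieces} give
\begin{align}
\norm{u_\lambda}_{L^\infty_xL^2_t(I)}&\lesssim\frac{\sigma^{1/2}}\lambda\Big(\norm{a_\lambda}_{L^2(I)}+\frac\lambda\sigma\sqrt{\abs IL}\Big),\label{ineq:usmooth}\\
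\norm{w_\mu}_{L^\infty_xL^2_t(I)}&\lesssim\sigma^{1/2}\Big(\norm{b_\mu}_{L^2(I)}+\frac\lambda\sigma\sqrt{\abs I}\,\delta\Big).\label{ineq:wsmooth}
\end{align}

Suppose first that $\kappa\le\nu$, so that $\sigma$ is comparable to $\lambda$. By H\"older's inequality, \eqref{ineq:frozen}, \eqref{ineq:usmooth} and $a_\lambda\lesssim1$,
\[
\abs{\int_I\int g_\kappa u_\lambda\bar w_\mu}\le\norm{g_\kappa}_{L^2_xL^\infty_t(I)}\norm{u_\lambda}_{L^\infty_xL^2_t(I)}\norm{w_\mu}_{L^2(I\times\Omega)}
\lesssim\Big(\frac\kappa\lambda\Big)^{1/2}\delta\sqrt{\abs IL}\;\norm{b_\mu}_{L^2(I)}.
\]
Summing over $I$ by the Cauchy--Schwarz inequality, and then over $\kappa\le\nu$, gives $O(\delta\sqrt{hL}\,\norm{b_\mu}_{L^2(J)})$. By \eqref{ineq:sums}, the sum over $\lambda$ and $\mu$ is $O(hL\delta^2)$.

Suppose next that $\kappa>\nu$, so that $\sigma=\kappa$. The functions $u_\lambda$ and $w_\mu$ are bounded and belong to $H^1$, so their product is in $H^1$ and
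\[
\int g_\kappa u_\lambda\bar w_\mu\,dx=\int\big(\phi\,u_\lambda\bar w_\mu+u_\lambda\grad\phi\cdot\grad\bar w_\mu+\bar w_\mu\grad\phi\cdot\grad u_\lambda\big)dx .
\]
We apply H\"older's inequality on $I\times\Omega$ as before, with \eqref{ineq:usmooth} for the first two terms and \eqref{ineq:wsmooth} for the third. The remaining factor is bounded in $L^2(I\times\Omega)$ by a constant times $\mu\norm{b_\mu}_{L^2(I)}$ in the first two terms, and $\norm{a_\lambda}_{L^2(I)}$ in the third. After summing over $I$ we obtain
\[
\abs{T_{\kappa\lambda\mu}}\lesssim\delta\norm{a_\lambda}_{L^2(J)}\norm{b_\mu}_{L^2(J)}+\frac\lambda\kappa\Big(\delta\sqrt{hL}\,\norm{b_\mu}_{L^2(J)}+\delta^2\sqrt h\,\norm{a_\lambda}_{L^2(J)}\Big).
\]
Because $\lambda$ and $\mu$ are comparable, $\sum_{\lambda,\mu}\norm{a_\lambda}_{L^2(J)}\norm{b_\mu}_{L^2(J)}\lesssim h\delta$. There are at most $2L$ values of $\kappa$, so the first term contributes $O(hL\delta^2)$. In the second term the sum over $\kappa>\nu$ is geometric, and \eqref{ineq:sums} again gives $O(hL\delta^2)$. This proves \eqref{ineq:main}.

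\medskip
It remains to carry out Yudovich's argument. Integrate \eqref{eq:energy} between two points of $J$ and apply \eqref{ineq:main} on the interval between them. For some $C_0=C_0(\Omega,M)$ and every $s\in J$, we get
\[
\delta^2\le D(s)^2+C_0\big(h^{1/3}+hL\big)\delta^2+C_0hK^{-1/2}.
\]
Fix $c\in(0,1)$ with $C_0(c^{1/3}+c)\le1/2$. If $h\le c/L$, then $\delta^2\le2D(s)^2+K^{-1/2}$. In other words, $D^2+K^{-1/2}$ at most doubles in a time $c/L$. Writing $\tau=\abs{t-s}$ and iterating,
\[
D(t)^2\le2^{1+\tau L/c}\big(D(s)^2+K^{-1/2}\big)=2K^{\tau/c}\big(D(s)^2+K^{-1/2}\big).
\]
Let $\tau\le c/4$. If $D(s)=0$, we send $K\to\infty$ and obtain $D(t)=0$. If $0<D(s)<1/2$, we choose $K$ with $D(s)^{-4}\le K<2D(s)^{-4}$ and obtain $D(t)\lesssim D(s)^{1-2\tau/c}$. Since $1-x\geq e^{-2x}$ on $[0,1/2]$, there is $C_1\geq1$ such that
\[
D(t)\le C_1D(s)^{\exp(-4\tau/c)}\qquad\text{for }\tau\le c/4 .
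\]
After increasing $C_1$, this also holds when $D(s)\geq1/2$, because $D\lesssim1$. Iterating in steps of length $c/4$ gives the same inequality for all $\tau$, with $C_1$ replaced by $C_1^{1+e^{-1}+e^{-2}+\cdots}\le C_1^2$. This is \eqref{ineq:stability}.
\end{proof}

\section{Well-Posedness in the Energy Space}\label{sec:wp}
With uniqueness in hand, the rest of the Cauchy theory follows from compactness and time reversibility, by an argument familiar from the nonlinear Schr\"odinger equation \cite[Chapter 3]{Cazenave03}. Let $Q$ be the ground state, that is, the positive radial decaying solution of $\Delta Q-Q+Q^3=0$ in $\Real^2$. Weinstein's inequality \cite{Weinstein83} states that
\begin{equation}\label{ineq:GN}
\norm f_4^4\le\frac{2\norm f_2^2}{\norm Q_{L^2(\Real^2)}^2}\norm{\grad f}_2^2
\end{equation}
on $H^1(\Real^2)$, and hence on $H^1_0(\Omega)$.

\begin{theorem}[Well-posedness]\label{thm:wp}
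Let $\Omega$ be as in Theorem \ref{thm:unique}.
\begin{itemize}
\item[(a)] For every $M$ there is $T=T(\Omega,M)>0$ such that all data of norm at most $M$ in $X$ give rise to a unique finite energy solution on $[-T,T]$.
\item[(b)] Every finite energy solution is continuous with values in $X$, and conserves mass and energy.
\item[(c)] The solution map in (a) is continuous from the ball of radius $M$ in $X$ to $C([-T,T];X)$.
\item[(d)] If $\norm{u(0)}_2<\norm Q_{L^2(\Real^2)}$, the solution exists for all time and is bounded in $X$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $Z$ be the sum of the three quadratic terms in \eqref{def:energy}. Then $Z^{1/2}$ is an equivalent Hilbert norm on $X$. The embedding $H^1\subset L^4$ is compact, so the cubic term $\int n\abs u^2$ is sequentially continuous for the weak topology of $X$.

(a) Let $\Pi$ be the projection onto the first $k$ eigenfunctions. Consider the Galerkin system
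\[
i\partial_tu+\Delta u=\Pi(nu),\qquad\partial_t^2n-\Delta n=\Delta\Pi\abs u^2
\]
with projected data. It conserves $\norm u_2$ and $\mathcal E$. The energy is not coercive for large mass, so we first show that mass cannot reach high frequencies quickly. For dyadic $R$, write $u=u^\flat+u^\sharp$ with $u^\flat=\sum_{\lambda<R}u_\lambda$. By \eqref{ineq:bernstein} we have $\norm{u^\flat}_\infty\lesssim R$. Also $\norm{u^\sharp(0)}_2^2\lesssim R^{-2}$, and
\[
\abs{\frac d{dt}\norm{u^\sharp}_2^2}=\abs{\frac d{dt}\norm{u^\flat}_2^2}\le2\norm n_2\norm u_2\norm{u^\flat}_\infty\lesssim RZ^{1/2}.
\]
From $\abs{\int n\abs u^2}\le\frac14\norm n_2^2+\norm u_4^4$ we get $Z\le2\mathcal E+2\norm u_4^4$. By \eqref{ineq:GN}, $\norm u_4^4\lesssim R^2+\norm{u^\sharp}_2^2Z$. Therefore
\[
Z(t)\le C_2R^2+C_2\Big(R^{-2}+R\abs t\sup_{\abs s\le\abs t}Z(s)^{1/2}\Big)Z(t),
\]
where $C_2=C_2(\Omega,M)$ is taken larger than $Z(0)$. Choose $R$ so that $C_2R^{-2}\le1/4$, and then $T$ so that $C_2RT(4C_2R^2)^{1/2}\le1/4$. A continuity argument gives $Z\le2C_2R^2$ on $[-T,T]$, uniformly in $k$.

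Each coefficient of $(u,n,\partial_tn)$ is then Lipschitz in time, uniformly in $k$. Along a subsequence, the approximations converge weakly in $X$ at every time, and their first components converge strongly in $L^4$. The limit is a finite energy solution, and it is unique by Theorem \ref{thm:unique}. It conserves mass, obeys the same bound on $Z$, and satisfies $\mathcal E(t)\le\mathcal E(0)$ on $[-T,T]$ by weak lower semicontinuity.

(b) Consider a finite energy solution bounded by $M$. By Theorem \ref{thm:unique}, near any time $s$ it agrees with the Galerkin limit issued from its value at $s$. Thus $\mathcal E(t)\le\mathcal E(s)$ whenever $\abs{t-s}\le T$. Exchanging $s$ and $t$ shows that $\mathcal E$ is constant, and the mass is constant as well. The cubic term is continuous in time, and hence so is $Z$. Weak continuity and continuity of the norm imply strong continuity.

(c) Let a sequence of data in the ball converge in $X$. Denote the corresponding triples $(u,n,\partial_tn)$ by $U_k$, and the one with the limiting data by $U$. Let $t_k\to t$ in $[-T,T]$. The uniform bound from (a) and \eqref{ineq:stability} show that $U_k(t_k)\to U(t)$ weakly in $X$. The energies converge by (b). Hence the values of $Z$ converge, and the convergence is strong. As $(t_k)$ was arbitrary and $U$ is continuous, $U_k\to U$ uniformly on $[-T,T]$.

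(d) Let $\theta=\norm{u(0)}_2/\norm Q_{L^2(\Real^2)}<1$. By \eqref{ineq:GN},
\[
\abs{\int n\abs u^2dx}\le\sqrt2\,\theta\norm n_2\norm{\grad u}_2\le\theta Z .
\]
Thus $Z\le\mathcal E/(1-\theta)$ as long as the solution exists, and (a) can be iterated with a fixed time step.
\end{proof}

\section{Extension to Compact Surfaces}\label{sec:surfaces}
Now let $\Omega$ be a smooth, compact, connected Riemannian surface. If it has a boundary, we impose either Dirichlet or Neumann conditions, the same for $u$ and $n$. The spaces $H^s$ and $X$, and finite energy solutions, are defined as before from the corresponding Laplace--Beltrami operator.

\begin{theorem}[Compact surfaces]\label{thm:surfaces}
On such a surface, the conclusions of Theorem \ref{thm:unique} and of Theorem \ref{thm:wp}(a) and (c) hold. Every finite energy solution is continuous in $X$. There is $\eta=\eta(\Omega)>0$ such that the solution is global whenever $\norm{u(0)}_2<\eta$.
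\end{theorem}

\begin{remark}
For the flat torus this recovers the energy space results of \cite{Kishimoto13,Kishimoto22}. The theorem also covers the round sphere, where \eqref{ineq:cluster} is saturated by single eigenfunctions.
\end{remark}

\begin{proof}
The bound \eqref{ineq:cluster} holds by \cite{Hormander68} when there is no boundary, and by \cite{SmithSogge07} for both boundary conditions. Apart from \eqref{ineq:cluster}, the proofs of Lemmas \ref{lem:smoothing} and \ref{lem:products} and of Theorem \ref{thm:unique} use only the following facts: the area is finite, $H^1$ is the form domain of $A$, the space $H^1\cap L^\infty$ is an algebra, and $H^1\subset L^4$. All of these remain true, so the proofs apply unchanged.

The proof of Theorem \ref{thm:wp} needs two adjustments. First, if the constants lie in the kernel of $\Delta$, the mean value $\langle n\rangle$ is an affine function of time, determined by the data. The substitution
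\[
(u,n)\mapsto\Big(u\exp\Big(i\int_0^t\langle n\rangle\,ds\Big),\;n-\langle n\rangle\Big)
\]
preserves \eqref{def:Z}. It reduces the problem to the case where $n$ and $\partial_tn$ have mean zero, in which \eqref{def:energy} is defined. Second, we add $\norm u_2^2$ to both $\mathcal E$ and $Z$, and replace \eqref{ineq:GN} by $\norm f_4^4\le C(\Omega)\norm f_2^2\norm f_{H^1}^2$. The proofs of (a), (b) and (c) are then the same. Finally, $\abs{\int n\abs u^2}\le C(\Omega)\norm u_2Z$, which gives global existence for small mass as in (d).
\end{proof}

\section*{Appendix: Proof of Lemma \ref{lem:products}}
\begin{proof}
Summing \eqref{ineq:cluster} over unit intervals gives $\sum_{\lambda\le\omega_j<2\lambda}e_j(x)^2\lesssim\lambda^2$. Hence $P_\lambda$ has norm $O(\lambda)$ from $L^2$ to $L^\infty$ and, by duality, from $L^1$ to $L^2$. This proves \eqref{ineq:bernstein}.

A product of two bounded functions in $H^1$ belongs to $H^1$. By the Leibniz rule and \eqref{ineq:bernstein},
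\begin{equation}\label{ineq:twobounds}
\norm{f_\lambda g_\mu}_2\lesssim\min(\lambda,\mu)\norm{f_\lambda}_2\norm{g_\mu}_2,\qquad
\norm{f_\lambda g_\mu}_{H^1}\lesssim\lambda\mu\norm{f_\lambda}_2\norm{g_\mu}_2 .
\end{equation}
The first bound gives \eqref{ineq:product} when $\kappa\le\max(\lambda,\mu)$, and the second gives it otherwise.

For the last two estimates we argue by duality. Let $v=P_\lambda v$ with $\norm v_2=1$, and put $a_\mu=\mu\norm{u_\mu}_2$, so that $\sum a_\mu^2\le\norm u_{H^1}^2$. By \eqref{ineq:twobounds} and the Cauchy--Schwarz inequality,
\[
\norm{uv}_2\lesssim\sum_\mu\min(1,\lambda/\mu)\,a_\mu\lesssim\sqrt{\log2\lambda}\;\norm u_{H^1}.
\]
Interpolating between the two bounds in \eqref{ineq:twobounds},
\[
\norm{uv}_{H^{1/2}}\lesssim\sum_\mu\frac{\lambda}{\max(\lambda,\mu)^{1/2}}\,a_\mu\le\lambda\sum_\mu\mu^{-1/2}a_\mu\lesssim\lambda\norm u_{H^1}.
\]
Pairing $uv$ with $f$ and taking the supremum over $v$ proves \eqref{ineq:log} and \eqref{ineq:negative}.
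\end{proof}

\end{document}
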